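# Enhanced Superconductivity at Corners and the Ginzburg–Landau Boundary Condition for the Non-Linear BCS Functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full, non-linear BCS functional on planar domains with Dirichlet or Neumann walls at weak coupling. For a sector of any opening angle $\theta$ we determine the shift of the critical temperature to leading order. It is $1/\sin^2(\theta/2)$ times the shift for a half-plane if $\theta\le\pi$, and it agrees with the latter if $\theta\geq\pi$. For polygons in an external magnetic field we derive Ginzburg–Landau theory together with its boundary condition, which is of Robin type with an explicit negative extrapolation length. The proofs rest on a lower bound for the BCS functional that retains all Ginzburg–Landau coefficients.

**MSC Class:** 82D55 (Primary), 81Q10, 35Q56 (Secondary)

## 1 Introduction

Samoilenka and Babaev [17, 18] predicted that a BCS superconductor can be superconducting near its boundary while its bulk is normal. They traced this to Friedel oscillations. They also argued formally that it appears in Ginzburg–Landau (GL) theory as a Robin condition of the type introduced by de Gennes [2], with a negative extrapolation length.

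The rigorous results on this enhancement use the linearized BCS equation. At weak coupling, its critical temperature is higher on a half-line or half-plane than in the bulk [8, 15]. Roos and Seiringer [16] showed that it is higher still on a quadrant, and that the relative shifts tend to zero. For the non-linear functional on half-spaces, Roos [14] proved an upper bound which also gives a vanishing relative shift.

Two problems are singled out in [16]. The first is to compare corners and edges in the non-linear model. This requires control of global minimizers, and the linear criterion only tests local stability. (For spin-imbalanced systems, first-order transitions do occur [10].) The second is to derive GL theory in the presence of a boundary. The derivations [6, 3, 5] treat samples without boundary, and [7] concerns the Gross–Pitaevskii limit at low density. We solve both problems at weak coupling for planar domains with straight edges.

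Let $P\subset\mathbb R^2$ be a bounded simple polygon or an infinite sector of angle $\theta\in(0,2\pi)$, and let $\Omega=LP$ with $L>0$. Let $\mathbf A$ be a bounded Lipschitz vector field on $\mathbb R^2$, with $\mathbf A=0$ if $P$ is a sector. Put $\mathbf A_L(x)=L^{-1}\mathbf A(x/L)$ and
$$h_{\mathbf A}=(-i\nabla+\mathbf A_L)^2-\mu\quad\text{on }L^2(\Omega),$$
with Dirichlet or Neumann boundary conditions. We write $h$ for the operator without field. A state is an operator
$$0\le\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix}\le1$$
whose kernel $\alpha$ is symmetric and square integrable. The normal state $\Gamma_0$ has $\alpha=0$ and $\gamma=\gamma_0=(1+e^{h_{\mathbf A}/T})^{-1}$. The BCS free energy, measured from the normal state, is [6, 14]
$$\mathcal F_T(\Gamma)=\frac T2\,\mathcal H(\Gamma,\Gamma_0)-\lambda\iint_{\Omega\times\Omega}V(x-y)|\alpha(x,y)|^2\,dx\,dy,\tag{1.1}$$
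where
$$\mathcal H(\Gamma,\Gamma_0)=\operatorname{Tr}\big[\Gamma(\ln\Gamma-\ln\Gamma_0)+(1-\Gamma)(\ln(1-\Gamma)-\ln(1-\Gamma_0))\big].$$
The relative entropy $\mathcal H$ is defined as the increasing limit of its values on finite-dimensional compressions. It is jointly weakly lower semicontinuous and vanishes only for $\Gamma=\Gamma_0$ [12, Theorems 2 and 3].

**Assumption 1.1.** Let $\mu>0$. The interaction $V$ satisfies:

1. $V\ge0$ is radial, bounded and compactly supported;
2. $\int V(r)J_0(\sqrt\mu|r|)^2dr>\int V(r)J_m(\sqrt\mu|r|)^2dr$ for all $m\ge1$, where $J_m$ are the Bessel functions.

The second condition is the non-degeneracy assumption of [16]. Set $e_\mu=\frac1{2\pi}\int V(r)J_0(\sqrt\mu|r|)^2dr$. The bulk critical temperature $T_c=T_c(\lambda)$ is the temperature at which the operator $\frac{p^2-\mu}{\tanh((p^2-\mu)/2T)}-\lambda V$ on $L^2(\mathbb R^2)$ has lowest eigenvalue zero. It satisfies $\ln(\mu/T_c)=(\lambda e_\mu)^{-1}+O(1)$ as $\lambda\to0$ [9].

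We introduce two lengths and their ratio,
$$\xi(T)=\Big(\frac{7\zeta(3)\mu}{8\pi^2T^2}\Big)^{1/2},\qquad b(T)=\frac{12\pi^2e_\mu}{\int V}\,\frac{\sqrt\mu\,\xi(T)^2}{\ln^2(\mu/T)},\qquad\varepsilon(T)=\frac{\xi(T)}{b(T)},\tag{1.2}$$
and write $b_c,\varepsilon_c$ for the values at $T_c$. Thus
$$\varepsilon_c^2=\frac1{126\pi^2\zeta(3)}\Big(\frac{\int V}{e_\mu}\Big)^2\frac{T_c^2}{\mu^2}\ln^4\frac\mu{T_c}.$$

For the sector of angle $\theta$ define
$$T_-^\theta=\inf\{T:\Gamma_0\text{ minimizes }\mathcal F_T\},\qquad T_+^\theta=\sup\{T:\Gamma_0\text{ is not the unique minimizer of }\mathcal F_T\}.$$
The sector is superconducting below $T_-^\theta$ and normal above $T_+^\theta$. Our first theorem locates both temperatures.

**Theorem 1.2.** *Let $V$ satisfy Assumption 1.1 and let $0<\theta<2\pi$. For either boundary condition,*
$$\lim_{\lambda\to0}\frac{T_\pm^\theta-T_c}{\varepsilon_c^2\,T_c}=\sigma_\theta:=\begin{cases}1/\sin^2(\theta/2),&\theta\le\pi,\\ 1,&\theta\ge\pi.\end{cases}\tag{1.3}$$

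**Remark 1.3.** For $\theta<\theta'\le\pi$ and small $\lambda$ we obtain $T_c<T_-^{\theta'}\le T_+^{\theta'}<T_-^\theta$. In particular, there are temperatures at which the quadrant is superconducting while the normal state is the unique global minimizer on the half-plane. The shift for the quadrant is asymptotically twice the shift for the half-plane. The proof shows that the linear critical temperatures of [15, 16] also satisfy (1.3).

The second theorem identifies $-b_c$ as the extrapolation length. For a polygon $P$ and $\tau\in\mathbb R$ define, on $H^1(P)$,
$$\mathcal E_\tau(\Psi)=\int_P\Big(|(-i\nabla+2\mathbf A)\Psi|^2+\tau|\Psi|^2+\frac12|\Psi|^4\Big)-\int_{\partial P}|\Psi|^2 .\tag{1.4}$$
Its natural boundary condition is $\mathbf n\cdot(\nabla+2i\mathbf A)\Psi=\Psi$, where $\mathbf n$ is the outer normal.

**Theorem 1.4.** *Let $V$ satisfy Assumption 1.1, let $P$ be a polygon and let $\tau\in\mathbb R$. Take $L=b_c$ and $T=T_c(1+\tau\varepsilon_c^2)$. For either boundary condition, as $\lambda\to0$,*
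$$\inf\mathcal F_T=\frac{\mu\,\varepsilon_c^2}{8\pi}\big(\min\mathcal E_\tau+o(1)\big).\tag{1.5}$$
*Suppose that $\mathcal F_T(\Gamma_\lambda)\le\inf\mathcal F_T+o(\varepsilon_c^2)$. Then every sequence $\lambda\to0$ has a subsequence along which, for some minimizer $\Psi$ of $\mathcal E_\tau$,*
$$\iint_{\Omega\times\Omega}V(x-y)\Big|4\pi e_\mu\lambda\,\alpha_\lambda(x,y)-\frac{\sqrt\mu}{b_c}J_0(\sqrt\mu|x-y|)\,\Psi\Big(\frac y{b_c}\Big)\Big|^2dx\,dy\to0.\tag{1.6}$$

**Remark 1.5.** The length $b_c$ is the sample size at which the surface and gradient terms are comparable. Our regularity and decay assumptions on $V$ are stronger than those of [16]. We do not prove that $T_-^\theta=T_+^\theta$ exactly, and we do not treat curved edges or three dimensions.

Section 1.1 states three lemmas and deduces Theorem 1.2 from them. The first two are proved in Section 2. Sections 3 and 4 provide estimates on one-particle operators and on the boundary layer, which lead to the third lemma in Section 5. Theorem 1.4 is proved in Section 6, and the auxiliary lemmas in Section 7.

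### 1.1 Proof strategy

By scaling we take $\mu=1$. Let $v=V^{1/2}$ be supported in $|r|\le R$, with $R\geq1$, and put $\Lambda=\ln(1/T)$. We identify kernels with operators. The product $v\phi$ means $v(x-y)\phi(x,y)$. Constants may depend on $V$, $P$, $\mathbf A$ and the integer $k$ introduced below. In the sign $\mp$, the upper choice belongs to Dirichlet walls.

We abbreviate $\sum_\omega=4T\sum_{n\ge0}$, where $\omega=(2n+1)\pi T$, and define
$$F_{j,\omega}(E)=\frac{(E+i\omega)^j}{(E^2+\omega^2)^{(j+1)/2}},\qquad j\in\mathbb Z.\tag{1.7}$$
Then $F_{1,\omega}=(E-i\omega)^{-1}$ and $|F_{j,\omega}|=F_{0,\omega}$. For symmetric $\phi\in L^2(\Omega\times\Omega)$ and $\Delta=v\phi$, put
$$M_{j,\omega}=F_{j,\omega}(h_{\mathbf A})\,\Delta\,F_{j,\omega}(\bar h_{\mathbf A})^*\Delta^*,\qquad\mathcal G(\phi)=\frac{\|\phi\|^2}\lambda-\sum_\omega\ln|\det(1+M_{1,\omega})|.\tag{1.8}$$
This is the familiar free energy of a gap function, see for instance [18].

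**Lemma 1.6.** *We have $4\inf\mathcal F_T=\inf\mathcal G$, and $4\mathcal F_T(\Gamma)\ge\mathcal G(-2\lambda v\alpha)$ for every state $\Gamma$.*

For odd $k\geq1$, let $\mathbf G=(G_m)$ be the family that contains, for each $\omega$, the three functions
$$\sqrt{4T(1-k^{-2})}\,F_{0,\omega},\qquad\sqrt{2T}\,k^{-1}F_{k,\omega},\qquad\sqrt{2T}\,k^{-1}F_{-k,\omega}.$$
It defines a self-adjoint operator, which preserves symmetry of kernels, by
$$S_k^{\mathbf A}\phi=v\sum_mG_m(h_{\mathbf A})\,\Delta\,G_m(\bar h_{\mathbf A})^*,\qquad\Delta=v\phi.\tag{1.9}$$
For $k=1$ the multiplier $\sum_mG_m(E)\overline{G_m(E')}$ equals $\frac{\tanh(E/2T)+\tanh(E'/2T)}{E+E'}$. So $S_1^{\mathbf A}$ is the Birman–Schwinger operator of the linear BCS equation [4, 16]. For every odd $k$ the multiplier lies in $[0,1/2T]$.

Finally, let
$$X_\omega=F_{0,\omega}(h_{\mathbf A})^{1/2}\Delta F_{0,\omega}(\bar h_{\mathbf A})^{1/2},\qquad\mathcal N(\phi)=\sum_\omega\operatorname{Tr}\big[X_\omega^*X_\omega-\ln(1+X_\omega^*X_\omega)\big]\geq0.$$

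**Lemma 1.7.** *For all $\lambda,T>0$, all symmetric $\phi$ and all odd $k\ge7$,*
$$\mathcal G(\phi)\ge\langle\phi,(\lambda^{-1}-S_k^{\mathbf A})\phi\rangle+\Big(1-\frac4{k-1}\Big)\mathcal N(\phi).\tag{1.10}$$

This inequality takes the place of the relative entropy bound of [6], which is also used in [14]. That bound loses part of the gradient term. In contrast, the multipliers of $S_k^{\mathbf A}$ and $S_1^{\mathbf A}$ differ only at fourth order in $E-E'$, and $\mathcal N$ has the correct quartic coefficient. No smallness of $\phi$ is needed.

It remains to analyze $S_k^{\mathbf A}$. Let $\kappa(E)=\sum_m|G_m(E)|^2=\tanh(E/2T)/E$. Let $a=a_T$ be the top eigenvalue of $v\kappa(p^2-1)v$ on $L^2(\mathbb R^2)$, with real normalized eigenfunction $\phi_{\rm b}$. Then $a_T$ decreases in $T$, and $a_{T_c}=1/\lambda$. In Section 3 we show that, as $T\to0$,
$$a=e_\mu\Lambda+O(1),\qquad\phi_{\rm b}\to\frac{vJ_0}{\sqrt{2\pi e_\mu}}\ \text{ in }L^2,\qquad T\frac{da}{dT}\to-e_\mu.\tag{1.11}$$

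Write $Q_k^{\mathbf A}=a-S_k^{\mathbf A}$ and $\iota\psi(x,y)=\phi_{\rm b}(x-y)\psi(y)$. For $u$ defined on $P$, let $u_L(x)=L^{-1}u(x/L)$ and
$$q(u)=\int_P|(-i\nabla+2\mathbf A)u|^2-\int_{\partial P}|u|^2.$$

**Lemma 1.8.** *Fix an odd $k\geq 1$. Let $T\to0$ and $L/b(T)\to1$.*

*(i) Suppose that $\phi=\phi_T$ is symmetric, $\|\phi\|\le C$ and $\langle\phi,Q_k^{\mathbf A}\phi\rangle\le C\varepsilon^2$. Then there are $u=u_T$, bounded in $H^1(P)$, such that $\|\phi-\iota u_L\|\to0$ and*
$$\langle\phi,Q_k^{\mathbf A}\phi\rangle\ge e_\mu\varepsilon^2(q(u)-o(1)).$$

*(ii) For $u\in C_c^\infty(\mathbb R^2)$ there are symmetric $\phi$ with $\|\phi-\iota u_L\|\to0$, $\|\phi\|_\infty\le C_u/L$ and*
$$\langle\phi,Q_k^{\mathbf A}\phi\rangle\le e_\mu\varepsilon^2(q(u)+o(1)).$$

*In both cases $\|\phi\|=\|u\|_{L^2(P)}+o(1)$.*

The surface term in $q$ arises at second order, from the Friedel wave that a slowly varying order parameter excites along each edge. This is the mechanism proposed in [18].

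*Proof of Theorem 1.2.* On a sector, $\inf q(u)/\|u\|^2=-\sigma_\theta$ by [11, Lemmas 2.6 and 2.8]. Since sectors are dilation invariant, Lemma 1.8 gives, for each odd $k$,
$$\sup\operatorname{spec}S_k^0=a_T+e_\mu\varepsilon(T)^2(\sigma_\theta+o(1))\qquad(T\to0),\tag{1.12}$$
where the spectrum is taken on symmetric kernels.

If $\sup\operatorname{spec}S^0_1>1/\lambda$, then $\mathcal G(s\phi)<0$ for some $\phi$ and small $s$. By Lemma 1.6, $\Gamma_0$ is then not a minimizer. If $\sup\operatorname{spec}S^0_7<1/\lambda$, Lemmas 1.6 and 1.7 show that $\mathcal F_T(\Gamma)\le0$ forces $v\alpha=0$, and hence $\Gamma=\Gamma_0$.

Let $\lambda$ be small. For $T\le T_c$ the first case holds by (1.12). For $T_c\le T\le2T_c$ we have $\lambda^{-1}-a_T=(e_\mu+o(1))\ln(T/T_c)$ by (1.11). So for fixed $\delta>0$, the first case holds in this range if $T/T_c\le1+(\sigma_\theta-\delta)\varepsilon_c^2$, and the second if $T/T_c\ge1+(\sigma_\theta+\delta)\varepsilon_c^2$.

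For $T\ge2T_c$ we have $\lambda^{-1}-a_T\ge e_\mu/2$. By (1.12), the second case then holds up to some $T_0$ independent of $\lambda$. For $T\ge T_0$ it holds because $\|S_7^0\|\le\|V\|_\infty/2T_0$. ∎

## 2 Reduction to a linear problem

### 2.1 Proof of Lemma 1.6

Let $\mathcal P(\Delta)$ denote the sum over $\omega$ in (1.8). We claim that
$$\min_\Gamma\big\{2T\mathcal H(\Gamma,\Gamma_0)+4\operatorname{Re}\langle\Delta,\alpha\rangle\big\}=-\mathcal P(\Delta).\tag{2.1}$$
The lemma follows from (2.1), because
$$-4\lambda\|v\alpha\|^2=\min_\phi\big\{\lambda^{-1}\|\phi\|^2+4\operatorname{Re}\langle v\phi,\alpha\rangle\big\},$$
with minimizer $\phi=-2\lambda v\alpha$.

Suppose first that $h_{\mathbf A}$ is a matrix, and put $H_\Delta=\begin{pmatrix}h_{\mathbf A}&\Delta\\ \Delta^*&-\bar h_{\mathbf A}\end{pmatrix}$. By the Gibbs principle, the minimum is attained at $(1+e^{H_\Delta/T})^{-1}$ and equals
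$$-2T\operatorname{Tr}\big[\ln\cosh(H_\Delta/2T)-\ln\cosh(H_0/2T)\big].$$
The product formula $\cosh(E/2T)=\prod_{n\geq0}(1+E^2/\omega^2)$ and the Schur complement formula for $\det(H_\Delta-i\omega)$ give (2.1). The minimizer has $\|\alpha\|_2\le C\|\Delta\|_2/T$, since Lipschitz functions of Hermitian matrices are Lipschitz in Hilbert–Schmidt norm.

In general, choose real finite-rank projections $\Pi_j\uparrow1$. Define $h_j$ on their ranges by $\Pi_j\gamma_0\Pi_j=(1+e^{h_j/T})^{-1}$, and put $\Delta_j=\Pi_j\Delta\Pi_j$. The resolvents of $h_j$, extended by zero, are continuous functions of $\Pi_j\gamma_0\Pi_j$. Hence they converge strongly to those of $h_{\mathbf A}$.

The corresponding operators $M_{1,\omega}$ therefore converge in trace norm. Their trace norms are at most $\omega^{-2}\|\Delta\|_2^2$, so the values of $\mathcal P$ converge as well. This proves "$\ge$" in (2.1). A weak limit point of the finite-dimensional minimizers is a state, and lower semicontinuity gives "$\le$". ∎

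### 2.2 Proof of Lemma 1.7

For a Hilbert–Schmidt operator $X$ put $Z_X=X(1+X^*X)^{-1}$. We first show that
$$\ln|\det(1+X^*Y)|\le\tfrac12\operatorname{Tr}\ln(1+X^*X)+\tfrac12\operatorname{Tr}\ln(1+Y^*Y)-\tfrac12\|Z_X-Z_Y\|_2^2.\tag{2.2}$$
By continuity it suffices to treat matrices. The map $I_X=\binom1X(1+X^*X)^{-1/2}$ is an isometry. The projection $\Pi_X=I_XI_X^*$ has off-diagonal blocks $Z_X$ and $Z_X^*$. The matrix
$$B=I_X^*I_Y=(1+X^*X)^{-1/2}(1+X^*Y)(1+Y^*Y)^{-1/2}$$
satisfies
$$\ln\det B^*B\le-\operatorname{Tr}(1-B^*B)=-\tfrac12\|\Pi_X-\Pi_Y\|_2^2\le-\|Z_X-Z_Y\|_2^2,$$
which is (2.2).

Now fix $\omega$, and let $X=X_\omega$, $Z=Z_X$ and $U=F_{1,\omega}/F_{0,\omega}$. The map $\mathcal UX=U(h_{\mathbf A})XU(\bar h_{\mathbf A})^*$ is unitary on Hilbert–Schmidt operators. It preserves singular values, and $Z_{\mathcal UX}=\mathcal UZ$. Since $\det(1+M_{1,\omega})=\det(1+X^*\mathcal UX)$, inequality (2.2) gives
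$$\ln|\det(1+M_{1,\omega})|\le\|X\|_2^2-N-\tfrac12\|Z-\mathcal UZ\|_2^2,\qquad N=\operatorname{Tr}[X^*X-\ln(1+X^*X)].$$
Moreover $\|X-Z\|_2^2\le2N$, because $s-\ln(1+s)\ge\frac{s^2}{2(1+s)}\ge\frac{s^3}{2(1+s)^2}$ for $s\geq0$.

The multiplication formula for $\sin^{-2}$ yields
$$\frac{k^2}{|1-e^{ik\vartheta}|^2}=\sum_{j=0}^{k-1}\frac1{|1-e^{i(\vartheta+2\pi j/k)}|^2}\ge\frac1{|1-e^{i\vartheta}|^2}+\frac{k-1}4.$$
By the Schwarz inequality in the spectral representation of $\mathcal U$, it follows that
$$k^{-2}\|X-\mathcal U^kX\|_2^2\le\|Z-\mathcal UZ\|_2^2+\frac4{k-1}\|X-Z\|_2^2.$$
Therefore
$$\ln|\det(1+M_{1,\omega})|\le(1-k^{-2})\|X\|_2^2+k^{-2}\operatorname{Re}\langle X,\mathcal U^kX\rangle-\Big(1-\frac4{k-1}\Big)N.$$
Summing over $\omega$ gives (1.10). ∎

## 3 Basic properties of the one-particle operators

From now on $T$ is small, $L/b\to1$, and $k$ is fixed. We drop the index $k$ and write $S,Q$ for the operators without field. For a function $\Phi$ on $[-1,\infty)$, let $\check\Phi(\rho)$, with $\rho=|r|$, be the convolution kernel of $\Phi(p^2-1)$ on $\mathbb R^2$. We regard $\mathbf G$ as an $\ell^2$-valued function. The three lemmas of this section are proved in Section 7.

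**Lemma 3.1.** *For all $j$ and $N$, and for $0<\omega\le1$,*
$$|\check F_{j,\omega}(\rho)|\le\frac{C_{j,N}}{\rho^{1/2}(\omega\rho)^{1/4}(1+\omega\rho)^N},\qquad|\check{\mathbf G}(\rho)|\le\frac{C_N}{\rho(1+T\rho)^N}.\tag{3.1}$$
*For bounded $\rho$ we have $\check\kappa(\rho)=\frac\Lambda{2\pi}J_0(\rho)+O(1+|\ln\rho|)$. For $\rho\ge1$,*
$$\check\kappa(\rho)=\frac{\operatorname{Re}[e^{i(\rho-\pi/4)}\beta(\rho)]}{\sqrt{2\pi^3\rho}}+O(\Lambda\rho^{-3/2}),\qquad\beta(\rho)=\ln_+\frac1{T\rho}+O(1),\quad\beta'(\rho)=O(\Lambda/\rho).\tag{3.2}$$
*In particular, $|\check\kappa(\rho)|\le C\Lambda\rho^{-1/2}$ for all $\rho$.*

**The bulk problem.** By Lemma 3.1, $v\kappa(p^2-1)v=\Lambda O_\mu+O(1)$ in norm, where $O_\mu$ has the kernel $\frac1{2\pi}v(r)J_0(|r-r'|)v(r')$. The non-zero eigenvalues of $O_\mu$ are $\frac1{2\pi}\int VJ_m^2$, $m\in\mathbb Z$. Assumption 1.1 and perturbation theory give the first two statements of (1.11), together with
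$$a-v\kappa(p^2-1)v\ge c\Lambda\,(1-|\phi_{\rm b}\rangle\langle\phi_{\rm b}|).\tag{3.3}$$
The eigenfunction $\phi_{\rm b}$ is radial. By its eigenvalue equation it is bounded uniformly in $T$ and supported in $|r|\le R$.

Define
$$t(E)=\int v\phi_{\rm b}\,J_0(\sqrt{1+E}\,|r|)\,dr,\qquad\text{so that }\check t=v\phi_{\rm b}.$$
This function is entire. Uniformly in $T$, it is bounded on compact sets and on $[-1,\infty)$, and $t(0)^2\to2\pi e_\mu$. The Feynman–Hellmann formula
$$T\frac{da}{dT}=-\frac1{8\pi T}\int_{-1}^\infty\frac{t(E)^2}{\cosh^2(E/2T)}\,dE$$
completes the proof of (1.11).

**Kernels on $\Omega$.** Let $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\ell=T^{-11/10}$, so that $\xi\ll\ell\ll L$.

**Lemma 3.2.** *Let $\check\Phi\in L^1(\mathbb R^2)$ be supported in $\rho\le5\ell$. For almost all $x,y\in\Omega$,*
$$\Phi(h)(x,y)=\check\Phi(|x-y|)+\int\check\Phi(\rho)\,d\varsigma_{xy}(\rho).$$
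*The signed measure $\varsigma_{xy}$ does not depend on $\Phi$, has total variation at most $C$, and is supported in $\rho\ge\max\{|x-y|,d(x)+d(y)\}$. If $B(y,6\ell)$ meets exactly one edge, the integral equals $\mp\check\Phi(|x-y^*|)$, where $y^*$ is the mirror image of $y$.*

In Sections 3–5 we cut off the kernels $\check F_{j,\omega}$ at $\rho=\ell$. We change $\mathbf G$, $\kappa=|\mathbf G|^2$ and $S^{\mathbf A}$ accordingly, and leave $a,\phi_{\rm b},t$ as they are. By (3.1), the discarded tails are $O(T^\infty)$ in $L^1\cap L^\infty$, with any polynomial weight. So all operators change by $O(T^\infty)$ in norm, and we may pass between the two versions whenever convenient. In particular $S\ge-1$.

With $w(\rho)=\rho^{-1}(1+T\rho)^{-3}$, Lemmas 3.1 and 3.2 give
$$|\mathbf G(h)(x,y)|\le Cw(|x-y|),\qquad|(\mathbf Gt)(h)(x,y)|\le Cw(1+|x-y|).\tag{3.4}$$
If $g$ is supported in a disc of radius $R$ and $\nu\ge\pi T$, then
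$$\|(h-i\nu)^{-1}g\|^2\le\frac C{\nu(1+\nu)}\|g\|^2.\tag{3.5}$$
This is trivial for $\nu\ge1$. For $\nu\le1$ it holds because Lemma 3.2 bounds the kernel of the truncated $|F_{1,\nu}|^2(h)$ by $C\|\check F_{1,\nu}\|_2^2\le C/\nu$.

Call a kernel *short* if it vanishes for $|x-y|>R$. Applying (3.5) to its columns and rows gives, for short $\Delta$,
$$\|F_{j,\omega}(h)\Delta\|_2^2+\|\Delta F_{j,\omega}(h)\|_2^2\le\frac C{\omega(1+\omega)}\|\Delta\|_2^2.\tag{3.6}$$
In particular $\|S\|\le C\Lambda$.

We shall also need
$$\|S\phi\|_\infty\le C\Lambda\|\phi\|_\infty,\qquad\|(1+d(y))^{-1/4}S\|\le C.\tag{3.7}$$
To see this, fix $y,y'$ and put $\rho=|y-y'|$. By (3.4), the kernel $S(x,y;x',y')$ has Schur norm at most $Cw(\rho)w(1+\rho)$ in $(x,x')$. Integration in $y'$ gives the first bound. For the second, the part $\rho\le1$ is bounded. The part $\rho\sim2^j$ is dominated by $C2^{-2j}1_{\rho\le2^{j+1}}$. Since $\int_{B(y',2^{j+1})}(1+d)^{-1/2}\le C2^{3j/2}$, the Schwarz inequality bounds its weighted norm by $C2^{-j/4}$, which is summable.

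**The magnetic field.** Write $h[\mathbf a]=(-i\nabla+\mathbf a)^2-1$.

**Lemma 3.3.** *Let $\mathbf a$ be a real vector field with $\|\mathbf a\|_\infty\le T$. Let $g$ be normalized and supported in a disc of radius $R$. For the untruncated functions, with $j$ zero or odd,*
$$\|(F_{j,\omega}(h[\mathbf a])-F_{j,\omega}(h))g\|\le C_j\|\mathbf a\|_\infty\omega^{-3/2}.$$
*If $g$ is real, then also $|\langle g,(\kappa(h[\mathbf a])-\kappa(h))g\rangle|\le C\|\mathbf a\|_\infty^2T^{-2}$.*

Taking $\mathbf a=\pm\mathbf A_L$ and using (3.6), we find
$$\|S^{\mathbf A}-S\|\le CL^{-1}\sum_\omega\omega^{-2}\le C\varepsilon.\tag{3.8}$$

A local change of gauge gives better bounds. Put
$$\Theta(x,y)=\mathbf A_L(y)\cdot(x-y),\qquad\mathbf a_y=(\mathbf A_L-\mathbf A_L(y))1_{B(y,2\ell)}.$$
Then $\|\mathbf a_y\|_\infty\le C\ell L^{-2}\le T^{5/2}$. Let $g$ be normalized and supported in $B(y,R)$. Finite propagation speed, as in Section 7.2, gives
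$$\mathbf G(h_{\mathbf A})e^{-i\Theta(\cdot,y)}g=e^{-i\Theta(\cdot,y)}\mathbf G(h[\mathbf a_y])g.\tag{3.9}$$
By Lemma 3.3 and (3.5),
$$\|(\mathbf G(h[\mathbf a_y])-\mathbf G(h))g\|\le CT^{3/2},\qquad|\langle g,(\kappa(h[\mathbf a_y])-\kappa(h))g\rangle|\le\begin{cases}CT^{3/2}&\text{always},\\ CT^3&\text{if $g$ is real.}\end{cases}\tag{3.10}$$

## 4 Asymptotics of the boundary layer

For $\psi\in H^1(\Omega)$ let
$$\|\psi\|_*^2=\xi^2\|\nabla\psi\|^2+\varepsilon^2\|\psi\|^2.$$
Thus $\|u_L\|_*$ is comparable to $\varepsilon\|u\|_{H^1(P)}$. We extend $\psi$ to $\mathbb R^2$ by the rescaled extension operator of $P$, which is bounded in $L^2$ and in $\|\cdot\|_*$. For every straight line, and for every decreasing function $\varrho\geq0$,
$$\int_{\rm line}|\psi|^2\le C\xi^{-1}\|\psi\|\|\psi\|_*\le C\Lambda^{-2}\|\psi\|_*^2,\qquad\int\varrho(d)|\psi|^2\le C\Lambda^{-2}\|\psi\|_*^2\int_0^\infty\varrho.\tag{4.1}$$
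The second bound follows from the first by integrating over lines parallel to the edges.

Along each edge we use Cartesian coordinates in which $y_1$ is the distance to that edge. Let $I$ be the part of the edge at distance at least $C_0\ell$ from the vertices, and put
$$\mathcal R=\{2R\le y_1\le2\ell,\ y_2\in I\}.$$
We choose $C_0$ so large that the $10\ell$-neighborhood of $\mathcal R$ meets no other edge. Let $\mathcal C$ be the union of the discs of radius $(C_0+2)\ell$ around the vertices. Then
$$\int_{\mathcal C}(1+d)^{-1/2}|\psi|^2+\int_{\mathcal C\cap\partial\Omega}|\psi|^2\le CT^{1/4}\|\psi\|_*^2.\tag{4.2}$$
For the first term, combine Hölder's inequality with $\|(1+d)^{-1/2}\|_{L^{20/19}(\mathcal C)}\le C\ell^{7/5}$ and the Sobolev bound $\|\psi\|_{40}^2\le CL^{1/10}\xi^{-2}\|\psi\|_*^2$. The second term reduces to the first, on slightly larger discs, by the trace inequality on strips of unit width.

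Let $\iota_s\psi$ be the symmetrization of $\iota\psi$. By Lemma 3.2, the kernel of $t(h)$ is short and bounded, and it equals $\check t(|x-y|)$ for $d(y)>R$. Hence
$$\|\iota_s\psi-\iota\psi\|\le CT\|\psi\|_*,\qquad\|v\iota f-t(h)f\|_2\le C\|1_{d\le R}f\|.\tag{4.3}$$
Here $f\in L^2(\Omega)$, and $t(h)f$ denotes the kernel $t(h)(x,y)f(y)$.

Define
$$K\phi=v\,\kappa(h)(v\phi),\qquad K_0\phi=1_\Omega\,v\,\kappa(p^2-1)(v\phi),\qquad W=K-K_0,$$
where $\phi$ is extended by zero in $K_0$. These operators act on the variable $x$ for fixed $y$. By Lemmas 3.1 and 3.2, the kernel of the fiber $W_y$ is bounded by $C\Lambda\,d(x)^{-1/4}d(x')^{-1/4}$ on $B(y,R)^2$. Consequently
$$\|W_y\|\le C\Lambda(1+d(y))^{-1/2}\,1_{d(y)\le2\ell}.\tag{4.4}$$

The *Friedel wave* of $\psi$ is the kernel that is given on each $\mathcal R$ by
$$Y(x,y)=\mp\frac{t(0)}{2\pi^{3/2}}\,\frac{v(x-y)}{\sqrt{y_1}}\operatorname{Re}\big[e^{i(x_1+y_1-\pi/4)}\beta(2y_1)\big]\psi(y),\qquad y\in\mathcal R,$$
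and vanishes for all other $y$.

**Lemma 4.1.** *Uniformly in $\psi\in H^1(\Omega)$:*

*(a) $\|W\iota\psi-Y\|+\|Q\iota_s\psi+Y\|+\|Q^{\mathbf A}\iota_s\psi+Y\|\le C\|\psi\|_*$.*

*(b) $a^{-1}\|Y\|^2=e_\mu\frac{\xi^2}b\int_{\partial\Omega}|\psi|^2+o(1)\|\psi\|_*^2$. In particular $\|Y\|^2\le C\Lambda\|\psi\|_*^2$.*

*(c) $|\langle\iota\psi,W\iota\psi\rangle|\le C\Lambda^{-1}\|\psi\|_*^2$.*

*(d) $\|SW\iota\psi\|\le C\Lambda^{7/8}\|\psi\|_*$.*

### 4.1 Proof of Lemma 4.1

**(a)** For $y\in\mathcal R$, Lemma 3.2 gives
$$W\iota\psi(x,y)=\mp v(x-y)\psi(y)\int\check\kappa(|x-z^*|)\,\check t(|z-y|)\,dz.$$
On the support of the integrand, $|x-z^*|=x_1+z_1+O(1/y_1)$. We insert (3.2) and use $\int e^{iz_1}\check t(|z-y|)dz=e^{iy_1}t(0)$. Outside the sets $\mathcal R$ we use (4.4). For $Y'=W\iota\psi-Y$ this yields
$$\|Y'(\cdot,y)\|\le C\Lambda\big[(1+d)^{-3/2}+1_{\mathcal C}(1+d)^{-1/2}\big]|\psi(y)|.$$
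By (4.1) and (4.2),
$$\|(1+d)^{1/4}Y'\|\le C\|\psi\|_*,\qquad|\langle\iota\psi,Y'\rangle|\le C\Lambda^{-1}\|\psi\|_*^2.\tag{4.5}$$

Next, with $\Delta=v\iota\psi$ we have
$$(S-K)\iota\psi=v\sum_mG_m(h)[\Delta,G_m(h)^*].$$
By (4.3), (4.1) and (3.6), replacing $\Delta$ by $t(h)\psi$ costs $O(\|\psi\|_*)$. What remains is $v\sum_m(G_mt)(h)[\psi,G_m(h)^*]$. By (3.4) its norm is at most
$$C\int w(1+|r|)w(|r|)\,\|\psi(\cdot+r)-\psi\|\,dr\le CT^{-1}\|\nabla\psi\|_{L^2(\mathbb R^2)}\le C\|\psi\|_*.$$
The eigenvalue equation for $\phi_{\rm b}$ gives
$$\|(a-K_0)\iota\psi\|\le C\Lambda\|1_{d\le R}\psi\|+O(T^\infty)\|\psi\|\le C\|\psi\|_*.$$
Hence $Q\iota\psi=-W\iota\psi+O(\|\psi\|_*)$. Now (a) follows from (4.5), (4.3) and (3.8).

**(b)** For $y_1\le2\ell$ we have $\int_I|\psi(y_1,y_2)-\psi(0,y_2)|^2dy_2\le C\ell T^2\|\psi\|_*^2$. So we may replace $\psi(y)$ by $\psi(0,y_2)$ in $Y$.

Expand the square of the real part. The terms containing $e^{\pm4iy_1}$ integrate in $y_1$ to $O(\Lambda^2)$, by an integration by parts. For the remaining term, (3.2) gives
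$$\int_{2R}^{2\ell}|\beta(2y_1)|^2\frac{dy_1}{y_1}=\frac{\Lambda^3}3+O(\Lambda^2).$$
The contribution of one edge to $\|Y\|^2$ is therefore
$$\Big(\frac{t(0)^2\int V}{24\pi^3}\Lambda^3+O(\Lambda^2)\Big)\int_I|\psi|^2+o(1)\|\psi\|_*^2.$$
After division by $a$, the coefficient becomes $(1+o(1))\frac{\int V}{12\pi^2}\Lambda^2=(1+o(1))e_\mu\xi^2/b$. We conclude with (4.1) and (4.2).

**(c)** On $\mathcal R$, the kernel $Y$ is a linear combination, with bounded coefficients, of $v(x-y)e^{\pm i(x_1-y_1)}g_\pm(y)$. Here
$$g_\pm(y)=1_{\mathcal R}(y)\,e^{\pm2iy_1}y_1^{-1/2}\beta_\pm(2y_1)\psi(y),\qquad\beta_+=\beta,\quad\beta_-=\bar\beta.$$
We integrate by parts in $y_1$ in $\int g_\pm\bar\psi$. By (4.1), the boundary terms and the terms containing a derivative of $y_1^{-1/2}\beta_\pm$ are $O(\Lambda^{-1})\|\psi\|_*^2$. The remaining term is at most
$$C\Lambda\|1_{\mathcal R}y_1^{-1/2}\psi\|\,\|\nabla\psi\|\le C\Lambda^{1/2}T\|\psi\|_*^2.$$
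Together with (4.5), this proves (c).

**(d)** By (4.5) and (3.7), $\|SY'\|\le C\|\psi\|_*$. By (3.6), the frequencies $\omega>1/\Lambda$ contribute an operator of norm $O(\ln\Lambda)$ to $S$. Its action on $Y$ is controlled by (b).

It remains to bound $S_<Y$, where $S_<$ contains the frequencies $\omega\le1/\Lambda$. We treat one edge at a time. By Lemma 3.2 we may replace $\Omega$ by a half-plane, and we then undo the truncation. The Schwarz inequality and (3.6) give
$$\|S_<Y\|^2\le C\Lambda\sum_{\omega\le1/\Lambda}\|F_{0,\omega}(h)^{1/2}(vY)F_{0,\omega}(h)^{1/2}\|_2^2.\tag{4.6}$$
By reflection in both variables and the triangle inequality, each squared norm in (4.6) is at most four times the same quantity on $\mathbb R^2$.

The Fourier transform of $vY$ at $(p,p')$ is bounded by $C\sum_\pm|\hat g_\pm(p+p')|$. Moreover, (3.1) and $|J_0(s)|\le Cs^{-1/4}$ imply, for $z\in\mathbb R^2$,
$$\int F_{0,\omega}(p^2-1)F_{0,\omega}((z-p)^2-1)\,dp=(2\pi)^3\int_0^\infty\check F_{0,\omega}(\rho)^2J_0(|z|\rho)\,\rho\,d\rho\le C|z|^{-1/4}\omega^{-3/4}.$$
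Summing over $\omega\le1/\Lambda$, we obtain
$$\|S_<Y\|^2\le C\Lambda^{3/4}\sum_\pm\int|z|^{-1/4}|\hat g_\pm(z)|^2dz.$$
The region $|z_1|\ge1$ contributes at most $C\|g_\pm\|^2\le C\Lambda\|\psi\|_*^2$ to the integral. For $|z_1|\le1$, an integration by parts gives
$$\Big|\int e^{-iz_1y_1}g_\pm\,dy_1\Big|\le C\Lambda\Big(|\psi(2R,y_2)|+|\psi(2\ell,y_2)|+\int_{2R}^{2\ell}\big(y_1^{-3/2}|\psi|+y_1^{-1/2}|\partial_1\psi|\big)dy_1\Big).$$
By (4.1), the right side has norm at most $C\|\psi\|_*$ in $L^2(dy_2)$. Since $|z_1|^{-1/4}$ is locally integrable, this region contributes $O(\|\psi\|_*^2)$. Hence $\|S_<Y\|^2\le C\Lambda^{7/4}\|\psi\|_*^2$. ∎

## 5 Proof of Lemma 1.8

### 5.1 Reduction to a scalar form

For $1\le N\le\infty$, let $\sum_m^{(N)}$ run over the members of $\mathbf G$ that belong to the first $N$ frequencies. Define
$$\mathcal J_N(x,y)=\frac12\sum_m\nolimits^{(N)}|(G_mt)(h)(x,y)|^2,$$
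$$\mathcal D_N(f)=\iint_{\Omega\times\Omega}\mathcal J_N(x,y)\,\big|f(x)-f(y)+2i\mathbf A_L(y)\cdot(x-y)f(y)\big|^2dx\,dy.$$
The kernel $\mathcal J_N$ vanishes for $|x-y|>2\ell$. By (3.4), its second and fourth moments are $O(T^{-2})$ and $O(T^{-4})$. For $d(y)>2\ell$ it equals a radial function $\mathcal J_N^0(x-y)$.

If $N\to\infty$ as $T\to0$, or if $N=\infty$, then
$$\frac12\int\mathcal J_N^0(r)|r|^2dr=\frac1{4\pi}\sum_m\nolimits^{(N)}\int_{-1}^\infty(1+E)\,|(G_mt)'|^2dE=(e_\mu+o(1))\xi^2.\tag{5.1}$$
The first equality is Plancherel's theorem. For the second, note that the three untruncated functions belonging to $\omega$ satisfy $\sum|G_m'|^2=4T(E^2+\omega^2)^{-2}$, whatever the value of $k$. The terms $|G_mt'|^2$ contribute $O(1/T)$, and so does the replacement of $(1+E)t^2$ by $t(0)^2$. The main term is therefore $\frac{t(0)^2}8\sum_\omega\omega^{-3}$, and $\sum_\omega\omega^{-3}=4\xi^2/\pi$.

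**Lemma 5.1.** *Let $\psi\in H^1(\Omega)$, let $\chi$ be symmetric, and put $\mathcal M^2=\|\psi\|_*^2+\|\chi\|^2$. Let*
$$\phi_1=\iota_s\psi+a^{-1}S\chi,\qquad\tilde\phi=e^{i\Theta}\phi_1,\qquad C_m=G_m(h_{\mathbf A})(v\phi_1)-(v\phi_1)G_m(\bar h_{\mathbf A}).$$
*Then, uniformly in $\psi$ and $\chi$,*
$$\langle\phi_1,Q^{\mathbf A}\phi_1\rangle=\langle\tilde\phi,(a-K_0)\tilde\phi\rangle+\frac12\sum_m\|C_m\|_2^2+o(\mathcal M^2).\tag{5.2}$$
*Moreover, for $f\in L^2(\Omega)$ with $\|f\|\le C\mathcal M/\varepsilon$, and with $\Lambda_N=\min\{\Lambda,1+\ln N\}$,*
$$\Big|\Big(\frac12\sum_m\nolimits^{(N)}\|C_m\|_2^2\Big)^{1/2}-\mathcal D_N(f)^{1/2}\Big|\le C\Lambda_N^{1/2}\big(\|\tilde\phi-\iota f\|+\|1_{d\le R}f\|\big)+CT^{1/2}\mathcal M.\tag{5.3}$$

*Proof.* The kernel $\phi_1$ is short and $\|\phi_1\|\le C\mathcal M/\varepsilon$. Hence $\|\tilde\phi-\phi_1\|\le CT\mathcal M$, and by (4.3)
$$\tilde\phi=\iota\psi+a^{-1}S\chi+O(T\mathcal M).\tag{5.4}$$
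The two terms of $C_m$ are transposes of each other. Expanding $\|C_m\|_2^2$ therefore gives
$$\langle\phi_1,S^{\mathbf A}\phi_1\rangle=\sum_m\|G_m(h_{\mathbf A})(v\phi_1)\|_2^2-\frac12\sum_m\|C_m\|_2^2.$$

We apply (3.9) and (3.10) to each column of $v\tilde\phi$. The columns of $\iota\psi$ are multiples of real functions, and $\tilde\phi-\iota\psi=O(\mathcal M)$. So the first sum equals $\langle\tilde\phi,K\tilde\phi\rangle$ up to an error
$$CT^3\|\psi\|^2+CT^{3/2}\big(\|\psi\|\mathcal M+\mathcal M^2\big)=o(\mathcal M^2).$$

To prove (5.2) it remains to show that $\langle\tilde\phi,W\tilde\phi\rangle=o(\mathcal M^2)$. We expand using (5.4).

- The term quadratic in $\iota\psi$ is $O(\Lambda^{-1}\mathcal M^2)$ by Lemma 4.1(c).
- The mixed term is $O(\Lambda^{-1/8}\mathcal M^2)$ by Lemma 4.1(d).
- The term quadratic in $a^{-1}S\chi$ is $O(\Lambda^{-1}\mathcal M^2)$ by (4.4) and (3.7).
- The remainder in (5.4) contributes $O(T\Lambda\mathcal M^2)$ by Lemma 4.1(a), (b).

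For (5.3), write $v\tilde\phi=t(h)f+\Delta'$, where $\Delta'$ is short. By (3.9),
$$G_m(h_{\mathbf A})(v\phi_1)(x,y)=e^{-i\Theta(x,y)}(G_mt)(h)(x,y)f(y)+\text{error}.$$
By (3.10), (3.6) and (4.3), the square root of the sum of the squared errors is bounded by the right side of (5.3).

The kernel of $(G_mt)(h)$ is symmetric. So the main term minus its transpose has modulus
$$|(G_mt)(h)(x,y)|\,\big|f(x)-e^{-i(\mathbf A_L(x)+\mathbf A_L(y))\cdot(x-y)}f(y)\big|.$$
The phase factor equals $1-2i\mathbf A_L(y)\cdot(x-y)+O(|x-y|^2/L^2)$. By the fourth moment bound, the last term costs at most $C\varepsilon^2\|f\|\le CT^{1/2}\mathcal M$. ∎

We also need a Poincaré inequality, which is proved in Section 7.4.

**Lemma 5.2.** *There is a constant $d_0\geq R$ such that for every $f\in L^2(\Omega)$ there is $g\in H^1(\Omega)$ with*
$$\|g\|_*^2+\|1_{d>d_0}(f-g)\|^2\le C\big(\mathcal D_1(f)+\varepsilon^2\|f\|^2\big).$$

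For $s\ll L$, let $\Omega^{(s)}\subset\{d\geq s\}$ be the domain obtained by moving all edges inward by $s$. There is a bi-Lipschitz map $\Xi_s:\Omega\to\Omega^{(s)}$ with $|\Xi_s(x)-x|\le Cs$ and $|D\Xi_s-1|\le Cs/L$. For a sector it is a translation. For a polygon it is affine on the triangles of a fixed triangulation.

### 5.2 The lower bound

Choose $\psi\in H^1(\Omega)$ to minimize $\|\psi\|_*^2+\|\phi-\iota_s\psi\|^2$, and put $\chi=\phi-\iota_s\psi$. We use the notation of Lemma 5.1, so the minimum is $\mathcal M^2$. Write
$$\Sigma(\psi)=e_\mu\frac{\xi^2}b\int_{\partial\Omega}|\psi|^2.$$

**Step 1: the surface term.** Let $\chi_1=a^{-1}S\chi$ and $\chi_2=\chi-\chi_1=\phi-\phi_1$. Then
$$\langle\chi,Q\chi\rangle-\langle\chi_1,Q\chi_1\rangle=\langle\chi_2,(a+S)\chi_2\rangle\ge(a-1)\|\chi_2\|^2.$$
By (3.8),
$$\langle\phi,Q^{\mathbf A}\phi\rangle-\langle\phi_1,Q^{\mathbf A}\phi_1\rangle\ge2\operatorname{Re}\langle Q^{\mathbf A}\iota_s\psi,\chi_2\rangle+(a-1)\|\chi_2\|^2-o(\mathcal M^2).$$
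We complete the square, using $(a-2)\|\chi_2\|^2$, and apply Lemma 4.1(a), (b). This gives
$$\langle\phi,Q^{\mathbf A}\phi\rangle\ge\langle\phi_1,Q^{\mathbf A}\phi_1\rangle+\|\phi-\phi_1\|^2-\Sigma(\psi)-o(\mathcal M^2).\tag{5.5}$$

**Step 2: passage to a scalar function.** Let $f(y)=\int_\Omega\phi_{\rm b}(x-y)\tilde\phi(x,y)\,dx$. By (5.4), (3.7) and (4.1),
$$\|f-\psi\|\le C\mathcal M,\qquad\|1_{d\le d_0}f\|\le C\Lambda^{-1}\mathcal M,\qquad\|f\|\le\|\phi\|+C\mathcal M.\tag{5.6}$$
By (3.3), the first term in (5.2) is at least $c\Lambda\|\tilde\phi-\iota f\|^2-o(\mathcal M^2)$.

In the second term of (5.2) we keep only the first $N=\lceil\Lambda\rceil$ frequencies. We apply (5.3) and the inequality $x^2\ge(1-\Lambda^{-1/2})y^2-\Lambda^{1/2}(x-y)^2$. Since $\Lambda^{1/2}\Lambda_N=o(\Lambda)$, the error involving $\tilde\phi-\iota f$ is absorbed by the first term. The other errors are $o(\mathcal M^2)$. With (5.5) we obtain
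$$\langle\phi,Q^{\mathbf A}\phi\rangle\ge(1-o(1))\mathcal D_N(f)+\tfrac13\|\phi-\iota f\|^2-\Sigma(\psi)-o(\mathcal M^2).\tag{5.7}$$

**Step 3: an a priori bound.** We use the function $g$ of Lemma 5.2 as a competitor for $\psi$. On $\{d\le d_0\}$ we bound $f$ by (5.6) and $g$ by (4.1). This yields
$$\mathcal M^2\le C\big(\mathcal D_N(f)+\|\phi-\iota f\|^2+\varepsilon^2\|f\|^2\big)+o(\mathcal M^2).$$
By (4.1) and (5.6), $\Sigma(\psi)\le C\varepsilon\|\psi\|\|\psi\|_*\le C\varepsilon(1+\mathcal M)\mathcal M$. Combining these bounds with (5.7) and the hypothesis on $\phi$ gives $\mathcal M\le C\varepsilon$.

**Step 4: the gradient term.** We use a mollification argument known from non-local characterizations of Sobolev norms [13]. Extend $f$ by $\psi$ outside $\Omega$. Let $f_\ell=f*\eta_\ell$, where $\eta_\ell$ is a standard mollifier of radius $\ell$. Since $\|f-\psi\|\le C\varepsilon$ and $\|\nabla\psi\|\le CT\varepsilon$,
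$$\|f_\ell-\psi\|\le C\ell T\varepsilon,\qquad\|\nabla f_\ell\|\le CT\varepsilon,\qquad\|D^2f_\ell\|\le C\ell^{-1}T\varepsilon.$$
Restricting to $d(y)>3\ell$ and applying Jensen's inequality, we get
$$\mathcal D_N(f)\ge\int\mathcal J_N^0(r)\,\big\|f_\ell(\cdot+r)-f_\ell+2ir\cdot\big((\mathbf A_Lf)*\eta_\ell\big)\big\|^2_{L^2(\Omega^{(4\ell)})}dr.$$
We replace the function inside the norm by $r\cdot(\nabla+2i\mathbf A_L)f_\ell$. This changes the square root of the right side by at most
$$CT^{-2}\|D^2f_\ell\|+CT^{-1}\ell L^{-2}\|f\|=o(\varepsilon).$$

Put $\psi'=f_\ell\circ\Xi_{4\ell}$. By (5.1) and the properties of $\Xi_{4\ell}$,
$$\mathcal D_N(f)\ge e_\mu\xi^2\|(\nabla+2i\mathbf A_L)\psi'\|^2_{L^2(\Omega)}-o(\varepsilon^2).$$
We also have $\|\psi'\|_*\le C\varepsilon$ and $\|\psi'-\psi\|\le C\ell T\varepsilon$. By (4.1), $\int_{\partial\Omega}|\psi'-\psi|^2\le C\ell T^2\varepsilon^2$, so $\Sigma(\psi')=\Sigma(\psi)+o(\varepsilon^2)$.

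Part (i) now follows from (5.7), with $u$ defined by $u_L=\psi'$. The statement about $\|\phi\|$ holds because $0\le\|u_L\|^2-\|\iota u_L\|^2\le\|1_{d\le R}u_L\|^2\to0$. ∎

### 5.3 The upper bound

Let $\psi=u_L$. We apply Lemma 5.1 with $\chi=0$, $f=\psi$ and $N=\infty$. By (5.4) and (4.1),
$$\|\tilde\phi-\iota\psi\|+\|1_{d\le R}\psi\|\le C\varepsilon/\Lambda.$$
So the first term in (5.2) is $O(\varepsilon^2/\Lambda)$, and the right side of (5.3) is $o(\varepsilon)$.

In $\mathcal D_\infty(\psi)$, the layer $d(y)\le2\ell$ contributes $O(\varepsilon^2\ell/L)$. Elsewhere we use Taylor's formula and (5.1). Hence
$$\langle\iota_s\psi,Q^{\mathbf A}\iota_s\psi\rangle\le e_\mu\xi^2\|(\nabla+2i\mathbf A_L)\psi\|_{L^2(\Omega)}^2+o(\varepsilon^2).$$

Now take $\phi=a^{-1}S\iota_s\psi=\iota_s\psi-a^{-1}Q\iota_s\psi$. Since $Q^{\mathbf A}\le a+1$, Lemma 4.1(a), (b) gives
$$\langle\phi,Q^{\mathbf A}\phi\rangle\le\langle\iota_s\psi,Q^{\mathbf A}\iota_s\psi\rangle-\Sigma(\psi)+o(\varepsilon^2),$$
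as well as $\|\phi-\iota\psi\|\to0$. The bound on $\|\phi\|_\infty$ follows from (3.7). This proves part (ii). ∎

## 6 Proof of Theorem 1.4

In this section $P$ is a polygon, and the functions $F_{j,\omega}$ are untruncated.

**Lemma 6.1.** *Let $\phi$ be symmetric with $\|\phi-\iota u_L\|\to0$, where $u\in H^1(P)$ is fixed.*

*(i) If $u$ is smooth on $\bar P$ and $\|\phi\|_\infty\le C/L$, then for $j=0,1$,*
$$\frac12\sum_\omega\operatorname{Tr}M_{j,\omega}^2=\pi e_\mu^2\varepsilon^2\big(\|u\|_4^4+o(1)\big).$$

*(ii) In general, $\liminf\varepsilon^{-2}\mathcal N(\phi)\ge\pi e_\mu^2\|u\|_4^4$.*

*Proof.* (i) The operator $M_{j,\omega}^2$ is a product of four factors, each of the form $F_{j,\omega}(h_{\mathbf A})\Delta$ or $F_{j,\omega}(\bar h_{\mathbf A})^*\Delta^*$. Each factor has operator norm at most $C/(L\omega)$. By (3.6) and Lemma 3.3, it has Hilbert–Schmidt norm at most $C\omega^{-1/2}$. Therefore
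$$\|M_{j,\omega}\|\le C\varepsilon^2,\qquad\|M_{j,\omega}\|_2^2\le CL^{-2}\omega^{-3}.\tag{6.1}$$
By dominated convergence, it suffices to consider $\omega=(2n+1)\pi T$ with $n$ fixed.

Let $\Phi$ be $t$ times the truncated $F_{j,\omega}$. By Lemma 3.3, (3.6) and (4.3), the factors equal $\Phi(h)u_L$ or $\Phi(h)^*\bar u_L$, up to $o(\omega^{-1/2})$ in Hilbert–Schmidt norm. By Lemma 3.2,
$$\|\Phi(h)\|_2\le CL\omega^{-1/2},\qquad\|[\Phi(h),u_L]\|_2\le C(\ell/L)\,\omega^{-1/2}.$$
Commuting the factors, we find
$$\operatorname{Tr}M_{j,\omega}^2=\int_\Omega|u_L(y)|^4\,|\Phi|^4(h)(y,y)\,dy+o(L^{-2}\omega^{-3}).$$
By Lemma 3.2 again, this diagonal is $O(\omega^{-3})$ everywhere. For $d(y)>5\ell$ it equals
$$\frac1{4\pi}\int_{-1}^\infty|\Phi|^4dE=\frac{t(0)^4}{8\omega^3}(1+o(1)).$$
The claim follows from $\sum_\omega\omega^{-3}=4\xi^2/\pi$.

(ii) The even function $s^2-\ln(1+s^2)$ is convex. Hence $X\mapsto\operatorname{Tr}[X^*X-\ln(1+X^*X)]$ is convex. Its gradient $2XX^*X(1+X^*X)^{-1}$ has Hilbert–Schmidt norm at most $2\|X\|^2\|X\|_2$.

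We take the tangent at $\iota_su'_L$, for a smooth function $u'$, and use $\|X_\omega\|_2\le C\omega^{-1/2}\|\phi\|$. This gives
$$\mathcal N(\phi)\ge\mathcal N(\iota_su_L')-C\varepsilon^2\|u'\|_\infty^2\|u'\|_2\,\|\phi-\iota_su_L'\|.$$
Since $\operatorname{Tr}(X_\omega^*X_\omega)^2=\operatorname{Tr}M_{0,\omega}^2$, and $\|X_\omega\|=O(\varepsilon)$ at $\iota_su_L'$, part (i) yields
$$\liminf\varepsilon^{-2}\mathcal N(\phi)\ge\pi e_\mu^2\|u'\|_4^4-C\|u'\|_\infty^2\|u'\|_2\|u-u'\|_2.$$
Let $u'$ approximate $u1_{|u|\le M}$ in $L^4$, with $|u'|\le M$, and then let $M\to\infty$. The last term tends to zero because $u\in L^6(P)$. ∎

*Proof of Theorem 1.4.* We have $L/b(T)\to1$ and $\varepsilon/\varepsilon_c\to1$. By (1.11), $\lambda^{-1}-a=e_\mu\varepsilon^2(\tau+o(1))$. Put
$$E(u)=q(u)+\tau\|u\|_2^2+\pi e_\mu\|u\|_4^4=\frac{\mathcal E_\tau(\sqrt{2\pi e_\mu}\,u)}{2\pi e_\mu}.$$

**Upper bound.** For smooth $u$, take $\phi$ from Lemma 1.8(ii) with $k=1$. Expanding the logarithm with the help of (6.1), we get
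$$\mathcal G(\phi)=\langle\phi,(\lambda^{-1}-S_1^{\mathbf A})\phi\rangle+\frac12\sum_\omega\operatorname{Re}\operatorname{Tr}M_{1,\omega}^2+O(\varepsilon^4)\le e_\mu\varepsilon^2(E(u)+o(1)).$$
By density, $\inf\mathcal G\le e_\mu\varepsilon^2(\min E+o(1))$.

**Boundedness.** Suppose that $\mathcal G(\phi)\le C\varepsilon^2$ and that $\|\phi\|\to\infty$ along a sequence. Fix $M>0$ and put $\phi'=M\phi/\|\phi\|$. Convexity of $s-\ln(1+s)$ gives $\mathcal N(\phi')\le M^2\mathcal N(\phi)/\|\phi\|^2$. Lemma 1.7 with $k=7$ therefore implies
$$\langle\phi',Q_7^{\mathbf A}\phi'\rangle+(\lambda^{-1}-a)M^2+\tfrac13\mathcal N(\phi')\le o(\varepsilon^2).$$
The space $H^1(P)$ embeds compactly into $L^2(P)$ and $L^2(\partial P)$. So Lemmas 1.8(i) and 6.1(ii) produce $u\in H^1(P)$ with $\|u\|_2=M$ and
$$q(u)+\tau M^2+\tfrac13\pi e_\mu\|u\|_4^4\le0.$$
But $q(u)\ge-CM^2$ and $\|u\|_4^4\ge M^4/|P|$, which is a contradiction for large $M$. Hence $\|\phi\|$ stays bounded.

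**Lower bound.** Let $\mathcal G(\phi)\le C\varepsilon^2$. By Lemma 1.7 and the previous step, Lemma 1.8(i) applies for every odd $k\ge7$. Using $k=7$, we pass to a subsequence along which $\|\phi-\iota u_L\|\to0$ for a fixed $u\in H^1(P)$. For any other $k$, the functions supplied by Lemma 1.8(i) then converge to the same $u$, strongly in $L^2$ and weakly in $H^1$. Lemmas 1.7 and 6.1(ii) give
$$\liminf\frac{\mathcal G(\phi)}{e_\mu\varepsilon^2}\ge q(u)+\tau\|u\|_2^2+\Big(1-\frac4{k-1}\Big)\pi e_\mu\|u\|_4^4.$$
As $k\to\infty$, the right side tends to $E(u)$. With Lemma 1.6, this proves (1.5).

Finally, let $\Gamma_\lambda$ be as in the theorem. By Lemma 1.6, the argument above applies to $\phi=-2\lambda v\alpha_\lambda$, and the limit $u$ must minimize $E$. By (1.11), statement (1.6) holds with $\Psi=-\sqrt{2\pi e_\mu}\,u$. ∎

## 7 Proofs of auxiliary lemmas

### 7.1 Proof of Lemma 3.1

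We have
$$\check\Phi(\rho)=\frac1{2\pi}\int_0^\infty\Phi(s^2-1)J_0(s\rho)\,s\,ds.$$
The derivatives of $F_{j,\omega}$ satisfy $|F_{j,\omega}^{(n)}(E)|\le C_{j,n}(|E|+\omega)^{-1-n}$. The same holds for $\kappa$, with $T$ in place of $\omega$.

Let $\eta(s)$ be smooth, supported in $[1/2,2]$ and equal to one near $s=1$. For $\omega\le1$, the parts containing $1-\eta$ are symbols of order $-2$ in $p$, uniformly in $\omega$ and $T$. Their kernels are $O((1+|\ln\rho|)(1+\rho)^{-N})$, which is consistent with all claims.

For $z\ge1/2$, the function $J_0(z)$ is a sum of $e^{\pm iz}$ times symbols of order $-1/2$. We decompose $\eta F_{j,\omega}$ smoothly into pieces with $|E|+\omega\sim2^n\omega$. For $\rho\ge1$, integration by parts bounds the kernel of each piece by $C\rho^{-1/2}(1+2^n\omega\rho)^{-N-1}$. For $\rho\le1$, the total is $O(\ln(2/\omega))$. Summation over $n$ gives the first bound in (3.1).

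For $\omega\ge1$, the function $\omega F_{j,\omega}(\omega p^2-1)$ is uniformly a symbol of order $-2$. Hence
$$|\check F_{j,\omega}(\rho)|\le C(\sqrt\omega\rho)^{-1/2}(1+\sqrt\omega\rho)^{-N}.$$
We square both bounds, extract a power of $(1+T\rho)^{-1}$, and compare the sum over $\omega$ with an integral. This gives the second bound in (3.1).

We turn to $\kappa$. For bounded $\rho$, we replace $sJ_0(s\rho)$ by $J_0(\rho)$ at the cost $O(1)$, and use $\int\eta\,\kappa(s^2-1)ds=\Lambda+O(1)$. For $\rho\ge1$, the asymptotics of $J_0$ give the first formula in (3.2) with
$$\beta(\rho)=\int\eta(s)\kappa(s^2-1)s^{1/2}e^{i(s-1)\rho}ds.$$
The region $|s-1|>1/\rho$ contributes $O(1)$, by an integration by parts. In the remaining region we replace the exponential by one at the cost $O(1)$, and obtain $\ln_+(1/T\rho)+O(1)$. Another integration by parts gives
$$\rho|\beta'(\rho)|\le\int\big|\partial_s\big[(s-1)\eta(s)\kappa(s^2-1)s^{1/2}\big]\big|\,ds\le C\Lambda.\qquad∎$$

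### 7.2 Proof of Lemma 3.2

First let $\Omega$ be a sector of angle $\theta$. Put $\gamma=\pi/\theta$, and let $x,y$ have polar coordinates $(r,\vartheta)$ and $(r',\vartheta')$ with $0<\vartheta,\vartheta'<\theta$. If $\check\Phi$ is a Gaussian, Carslaw's formula for the heat kernel [1] states that
$$\Phi(h)(x,y)=H(\vartheta-\vartheta')\mp H(\vartheta+\vartheta'),$$
where, with $\rho_z^2=r^2+r'^2+2rr'\cosh z$,
$$\begin{aligned}H(\varphi)={}&\sum_{j:\,|\varphi+2j\theta|<\pi}\check\Phi\Big(\sqrt{r^2+r'^2-2rr'\cos(\varphi+2j\theta)}\Big)\\&-\frac1{2\theta}\sum_\pm\int_0^\infty\check\Phi(\rho_z)\,\frac{\sin\gamma(\pi\pm\varphi)}{\cosh\gamma z-\cos\gamma(\pi\pm\varphi)}\,dz.\end{aligned}$$
One obtains this form from the angular eigenfunction expansion, using Schläfli's integral for $I_{\gamma|m|}$ and Poisson summation.

The sum has boundedly many terms. Each of the two weights has $L^1(dz)$-norm at most $\theta$. Since $r'dr'\le\rho_zd\rho_z$, the Schur test bounds the operator on the right by $C\|\check\Phi\|_1$. The same bound holds for $\Phi(h)$. Gaussians span a dense subspace of the radial functions in $L^1$, so the formula holds for every radial $\check\Phi\in L^1$.

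Each argument of $\check\Phi$ in the sum is the length of a billiard path from $x$ to $y$. Apart from the straight segment, all these paths touch $\partial\Omega$. Also $\rho_z\ge r+r'$. So all arguments other than that of the direct term are at least $\max\{|x-y|,d(x)+d(y)\}$. If the direct term is absent, the segment leaves $\Omega$. Then $|x-y|\ge d(x)+d(y)$, and we include $-\delta_{|x-y|}$ in $\varsigma_{xy}$. For $\theta=\pi$ the formula reduces to a single reflection.

Now let $\check\Phi$ be supported in $\rho\le s_0$. Then
$$\Phi(h)=\int_{-s_0}^{s_0}m(s)\cos(s\sqrt{h+1})\,ds,$$
where $m\in L^1$ is the marginal of $\check\Phi$ in one coordinate. The wave equation has propagation speed one, also in the presence of a bounded vector potential. So the kernel at $(\cdot,y)$ depends only on the operator in $B(y,s_0)$. In $B(y,10\ell)$, a polygon coincides with a sector, a half-plane or the plane. This proves the lemma. ∎

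### 7.3 Proof of Lemma 3.3

Let $\delta=\|\mathbf a\|_\infty$, $R_\nu=(h-i\nu)^{-1}$ and $R_\nu'=(h[\mathbf a]-i\nu)^{-1}$. On the form domain we use the norm
$$|f|_\nu^2=\|f\|^2+(1+\nu)^{-1}\|\nabla f\|^2.$$
The form $B=h[\mathbf a]-h$ has norm at most $C\delta(1+\nu)^{1/2}$ on this space. Both resolvents map the dual space into it with norm at most $C/\nu$. From (3.5) and $\|\nabla R_\nu g\|^2\le\|R_\nu g\|^2+\|R_\nu g\|$ we get
$$|R_\nu g|_\nu\le C\nu^{-1/2}(1+\nu)^{-1/2}.$$
The resolvent identity then gives $|(R_\nu'-R_\nu)g|_\nu\le C\delta\nu^{-3/2}$.

The first claim follows, with a telescoping sum for the powers, from
$$F_{2l+1,\omega}=\sum_{n=0}^l\binom ln\frac{(2i\omega)^n}{(E-i\omega)^{n+1}},\qquad F_{0,\omega}=\frac2\pi\int_\omega^\infty\frac{\operatorname{Im}(E-i\nu)^{-1}}{\sqrt{\nu^2-\omega^2}}\,d\nu,\tag{7.1}$$
and from the same estimates with $-i$ in place of $i$.

For real $g$, let $f=R_\nu g$, so that $R_\nu^*g=\bar f$. Then
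$$\langle g,(R_\nu'-R_\nu)g\rangle=-\langle\bar f,Bf\rangle-\langle\bar f,B(R_\nu'-R_\nu)g\rangle.$$
In the first term, the contributions linear in $\mathbf a$ cancel, leaving $-\int|\mathbf a|^2f^2$. Both terms are therefore $O(\delta^2\nu^{-2})$. The second claim follows from $\kappa=\sum_\omega\omega^{-1}\operatorname{Im}F_{1,\omega}$. ∎

### 7.4 Proof of Lemma 5.2

Let $\Phi$ be $t$ times the truncated $F_{k,\pi T}$. Put
$$\mathcal J(x,y)=T|\Phi(h)(x,y)|^2,\qquad\mathcal D(f)=\iint\mathcal J(x,y)|f(x)-f(y)|^2dx\,dy.$$
Then $\mathcal D(f)\le C(\mathcal D_1(f)+\varepsilon^2\|f\|^2)$. By Lemmas 3.1 and 3.2,
$$\mathcal J(x,y)\le CT^2(T|x-y|)^{-3/2}(1+T|x-y|)^{-6}.\tag{7.2}$$

**An averaged lower bound.** The free kernel of $T|\Phi|^2$ at $\rho=0$ equals $t(0)^2/4\pi+o(1)$. It is $O(\rho^{-1/2})$ for large $\rho$, by the decay of $J_0$. Lemma 3.2 therefore shows that
$$\int_\Omega\mathcal J(x,y)\,dx=T|\Phi|^2(h)(y,y)\ge2c\qquad\text{for }d(y)>d_0,$$
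if $d_0$ is a sufficiently large constant. Let $\Omega'=\Omega^{(\delta/T)}$. The set $\Omega\setminus\Omega'$ lies in finitely many strips of width $C\delta/T$. By (7.2), we can fix $\delta>0$ so small that
$$\int_{\Omega'}\mathcal J(x,y)\,dx\ge c\qquad\text{for }d(y)>d_0.\tag{7.3}$$

**A pointwise lower bound.** For $\rho>R$, the kernel of $t(E)/(E-z)$ is $\frac i4t(z)H_0^{(1)}(\sqrt{1+z}\,\rho)$, by the mean value property of the Helmholtz equation. At $z=i\pi T$, its $n$-th derivative in $z$ is $O(\rho^{n-1/2})$. With (7.1) and the asymptotics of the Hankel function, we get $|\check\Phi(\rho)|\ge c\rho^{-1/2}$ for $C\le\rho\le c/T$.

For $y\in\Omega'$, the correction term in Lemma 3.2 is at most $C_\delta T^{1/2}$. So we can fix $0<\delta'<\delta$ such that, with $s=\delta'/T$,
$$\mathcal J(x,y)\ge cT^2\qquad\text{for }y\in\Omega',\ s/2\le|x-y|\le s.\tag{7.4}$$

**Construction of $g$.** On $\Omega'$, let $g$ be the convolution of $f$ with a mollifier at scale $s$ supported in the annulus $s/2\le|r|\le s$. Then
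$$|g(y)-f(y)|^2+s^2|\nabla g(y)|^2\le Cs^{-2}\int_{s/2\le|x-y|\le s}|f(x)-f(y)|^2dx.$$
By (7.4),
$$\|g-f\|^2_{L^2(\Omega')}+\xi^2\|\nabla g\|^2_{L^2(\Omega')}\le C\mathcal D(f).$$
The domains $\Omega'/L$ are uniformly Lipschitz. Hence $g$ extends to $\mathbb R^2$ with $\|g\|_*^2\le C(\mathcal D(f)+\varepsilon^2\|f\|^2)$.

Finally, for $d(y)>d_0$, inequality (7.3) gives
$$c|f(y)-g(y)|^2\le3\int_{\Omega'}\mathcal J(x,y)\big(|f(y)-f(x)|^2+|f(x)-g(x)|^2+|g(x)-g(y)|^2\big)dx.$$
We integrate over $y$. By (7.2), the right side is then at most $C(\mathcal D(f)+\|g\|_*^2)$. ∎
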